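\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fJ}{\mathfrak J}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Nrd}{Nrd}
\numberwithin{equation}{section}

\begin{document}

\title[One-cusped manifolds of higher rank]{On one-cusped locally symmetric manifolds of higher rank}
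\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{22E40, 11E39, 11E57, 20G30}
\keywords{cusps, arithmetic groups, hermitian lattices, spinor norm, strong approximation}

\begin{abstract}
A locally symmetric space of finite volume is one-cusped if it lies within bounded distance of a geodesic ray.

For $\SL_n(\R)$ and $\SL_n(\C)$, we prove that the symmetric space covers a one-cusped manifold if and only if $n$ is divisible by $2$ or $3$. For each such $n\ge4$, these manifolds fill infinitely many commensurability classes.

For $\SU(a,b)$ with $a\ge b\ge9$, we prove that the symmetric space covers a one-cusped manifold if and only if $a=b$. Infinitely many of these spaces cover a one-cusped orbifold but no one-cusped manifold.
\end{abstract}
\maketitle

\section{Introduction}

The once-punctured torus and the figure-eight knot complement are the classical hyperbolic manifolds with a single cusp. The one-cusped congruence subgroups of the modular group were studied by Petersson \cite{Pt}, and those of Bianchi groups by Petersen \cite{Pe}. In higher dimensions such manifolds are much harder to find. Long and Reid \cite{LR} showed that certain flat $3$-manifolds cannot be the only cusp section of a hyperbolic $4$-manifold. The first one-cusped hyperbolic $4$-manifolds were built by Kolpakov and Martelli \cite{KM}, and the first one-cusped complex hyperbolic surfaces by Deraux and Stover \cite{DS}. In the opposite direction, Stover \cite{St} proved that the one-cusped arithmetic orbifolds of rank one lie in finitely many commensurability classes. In particular, their dimension is bounded.

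The problem of deciding whether a given symmetric space covers a one-cusped manifold makes equally good sense in higher rank. There McReynolds \cite{Mc} found an analogue of the Long--Reid obstruction for Hilbert modular surfaces. The main difficulty is torsion: passing to a principal congruence subgroup removes it, but creates many cusps. For irreducible symmetric spaces of rank at least two, we know of no earlier construction of a one-cusped manifold, and of no earlier obstruction other than the absence of lattices of rational rank one. We solve the problem for the real and complex special linear groups (see Section \ref{sec5}).

\begin{thm}\label{main1}
Let $n\ge2$ and let $X$ be the symmetric space of $\SL_n(\R)$ or of $\SL_n(\C)$.

(1) The space $X$ covers a one-cusped manifold if and only if $n$ is divisible by $2$ or $3$.

(2) If $n\ge4$ is divisible by $2$ or $3$, then $X$ covers infinitely many pairwise incommensurable orientable one-cusped manifolds.
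\end{thm}

Thus Stover's finiteness theorem has no analogue in higher rank, even for manifolds. The unitary groups behave differently (see Section \ref{sec7}).

\begin{thm}\label{main2}
Let $X$ be the symmetric space of $\SU(a,b)$. If $a=b$, then $X$ covers a one-cusped manifold. If $a>b\ge9$, then it does not.
\end{thm}

We also construct one-cusped manifolds for $\SL_n(\mathbb H)$ with $n\ge4$ even (see Theorem \ref{even}). The other groups of type $A$, and the groups of other types, are not treated here.

\medskip

Our general references are \cite{PR} for algebraic groups, \cite[Chapter 10]{Sc} for hermitian forms and \cite{Ti} for groups over local fields. For a number field $k$, we write $k_v$ for a completion, $\cO_v$ for its valuation ring, $k_\infty=k\otimes\R$, and $\A_f$ for the finite ad\`eles. The reduced norm is denoted by $\Nrd$.

Let $E/k$ be a quadratic extension with conjugation $x\mapsto\bar x$. Let $D$ be a central division algebra of degree $d$ over $E$ with an involution extending the conjugation, and let $V$ be a hermitian space of dimension $m$ over $D$. If $v$ splits in $E$ and $w\mid v$, then $\SU(V)(k_v)=\SL_m(D_w)$. Otherwise $D$ splits at $v$, and Morita equivalence turns $V$ into a hermitian space $V_v$ of dimension $md$ over $E_v$, defined up to scaling. An isotropic line of $V$ then becomes a totally isotropic $d$-dimensional subspace of $V_v$. For $m\ge3$ such subspaces exist at all finite non-split places. Landherr's Hasse principle therefore gives the following.
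\begin{equation}\label{iso}
\parbox{0.82\textwidth}{A space $V$ with $m\ge3$ is isotropic if $V_v$ has Witt index at least $d$ at every non-split real place $v$.}
\end{equation}

\begin{defn}
Let $X$ be a symmetric space of non-compact type and $\Gamma$ a lattice of isometries. The orbifold $\Gamma\backslash X$ is \emph{one-cusped} if it lies within bounded distance of a distance-minimizing geodesic ray.
\end{defn}

Suppose that $\Gamma$ is arithmetic and comes from an absolutely simple $k$-group $G$. By reduction theory, $\Gamma\backslash X$ is coarsely the cone over the quotient of the Tits building of $G$ by $\Gamma$ (see \cite{JM}). Hence it is one-cusped exactly when $G$ has $k$-rank one and $\Gamma$ is transitive on the proper parabolic $k$-subgroups. When $X$ has rank one, this just means that there is one end.

Section \ref{sec2} reduces the construction of examples to local questions. In Section \ref{sec3} we find torsion-free transitive groups over local division algebras, and in Section \ref{sec4} we use them for even $n$. Section \ref{sec5} treats odd $n$, where torsion is removed globally, by a spinor norm and Hilbert reciprocity. Section \ref{sec6} studies transitive subgroups of local unitary groups, and Theorem \ref{main2} is deduced in Section \ref{sec7}.

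\section{On cusps and torsion of congruence subgroups}\label{sec2}

Let $G$ be a simply connected absolutely simple $k$-group of $k$-rank one, and let $P$ be a proper parabolic $k$-subgroup. Let $\nu:P\to T$ be a surjection onto a torus. We assume that its kernel $P^1$ is an extension of a simply connected semisimple group by a unipotent group, and that each $k$-simple factor of the former is non-compact at some archimedean place. Put $T(k)^+=T(k)\cap\nu(P(k_\infty))$. The next lemma is a form of the usual adelic count of cusps.

\begin{lem}\label{cusp}
Let $U=\prod U_v$ be a compact open subgroup of $G(\A_f)$ and let $\Gamma=G(k)\cap U$. Suppose that

(1) $G(k_v)=U_vP(k_v)$ for all finite $v$;

(2) $T(\A_f)=T(k)^+\prod_v\nu(U_v\cap P(k_v))$.

\noindent Then $G(k)=\Gamma P(k)$, so that the quotient by $\Gamma$ is one-cusped.
\end{lem}

\begin{proof}
The fibres of $\nu$ are torsors under $P^1$. Hence $\nu(P(k))=T(k)^+$ by the Hasse principle \cite[Theorem 6.6]{PR}. Let $U_P=U\cap P(\A_f)$. By (2) and strong approximation for $P^1$ \cite[Theorem 7.12]{PR},
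$$P(\A_f)=U_PP^1(\A_f)P(k)=U_PP(k).$$
Together with (1), this gives $G(\A_f)=UP(k)$. If $g\in G(k)$ is written as $g=u\gamma$ with $u\in U$ and $\gamma\in P(k)$, then $u\in\Gamma$.
\end{proof}

Unless another choice is announced, $U_v$ will be a special maximal compact subgroup, given at almost all $v$ by a fixed global lattice. For such $U_v$, condition (1) is the Iwasawa decomposition \cite[3.3.2]{Ti}. In all our examples, diagonal matrices show that $\nu(U_v\cap P(k_v))$ is then the maximal compact subgroup of $T(k_v)$.

Torsion of large prime order is removed by a classical embedding argument. Let $Z$ be one of the fields
$$\Q,\quad\Q(\sqrt{-3}),\quad\Q(\sqrt{-23}),\quad\Q(\sqrt{649}),\quad\Q(\sqrt{-11},\sqrt{-19}).$$
Call a prime $\ell$ \emph{auxiliary} for $(Z,n)$ if it splits completely in $Z$ and is congruent to $1$ modulo every prime $\rho\le4n+1$. There are infinitely many auxiliary primes.

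\begin{lem}\label{large}
Let $D$ be a central division algebra of degree $d$ over $Z$, let $m\le3$ and put $n=md$. Suppose that $D_w$ is a division algebra for some place $w$ above an auxiliary prime. Then $\mathrm{GL}_m(D)$ has no element of prime order $\rho\ge5$.
\end{lem}

\begin{proof}
If $x$ is such an element, then $Z(\zeta_\rho)$ is a direct factor of $Z[x]$. Its degree over $Z$ is at most $n$, so $\rho\le4n+1$. For the fields listed, this degree is at least $4$. Since $w$ splits completely in $Z(\zeta_\rho)$, we obtain four non-zero orthogonal idempotents in $M_m(D_w)$. This is impossible for $m\le3$.
\end{proof}

\section{On transitive groups over local division algebras}\label{sec3}

In this section $p\in\{2,3\}$ and $k_v/\Q_p$ is unramified. Let $F\subset F'$ be the unramified extensions of $k_v$ of degrees $d$ and $2d$. Let $\varphi$ be the Frobenius automorphism of $F'/k_v$, and let $q$ be the size of the residue field of $F$. The division algebra of invariant $1/d$ is
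$$\Delta=\bigoplus_{i=0}^{d-1}F\Pi^i,\qquad\Pi a=\varphi(a)\Pi,\qquad\Pi^d=p.$$
We identify the right $\Delta$-space $\Delta^2$ with $F'\otimes_F\Delta$. Put $\Lambda=\cO_{F'}\otimes\cO_\Delta$ and $v_0=1\otimes1$. Let $P_v\subset\SL_2(\Delta)$ be the stabilizer of the line $v_0\Delta$. For $g\in P_v$ with $gv_0=v_0a$, put $\nu(g)=\Nrd(a)$.

The field $F'$ acts on $\Delta^2$ from the left, and so do the $\Delta$-linear maps
$$\tau(a\otimes\delta)=\varphi(a)\otimes\Pi\delta,\qquad c(a\otimes\delta)=\varphi^d(a)\otimes\delta.$$
They commute, and $\tau^d=pc$. The order $\fA=\End_{\cO_\Delta}(\Lambda)$ has radical $\fJ=\tau\fA$, and $\fJ^d=p\fA$. Define
$$\mathcal N=1+p\fJ+\sum_{j=1}^d\cO_{F'}\tau^j.$$
This is an open pro-$p$ subgroup of $\fA^\times$. It is normalized by $c$ and by the group $\mu_{q^2-1}$ of roots of unity in $F'$ of order prime to $p$. If $x\in\mathcal N$ is not in $1+p\fJ$, then
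\begin{equation}\label{lead}
x-1\equiv a\tau^j\pmod{\fJ^{j+1}}\quad\text{for some }a\in\cO_{F'}^\times\text{ and }1\le j\le d.
\end{equation}

\begin{lem}\label{N}
(1) The group $\mathcal N$ is torsion-free.

(2) For every $u\in v_0+\Lambda\Pi$, there is $g\in\mathcal N$ with $\Nrd(g)=1$ and $gv_0=u$.
\end{lem}

\begin{proof}
(1) Suppose that $x\in\mathcal N$ has order $p$. The group $1+p\fJ$ is torsion-free, so \eqref{lead} applies, and $x-1$ is invertible in $M_2(\Delta)$. Hence $x-1=-2$ if $p=2$, and $(x-1)^2=-3x$ if $p=3$. In both cases $(x-1)^{p-1}\equiv-p\pmod{p\fJ}$. Comparison with \eqref{lead} gives $j(p-1)=d$ and
$$-p\equiv b\tau^d=pbc\pmod{p\fJ}$$
for some $b\in\cO_{F'}^\times$. Thus $bc$ acts as $-1$ on $\Lambda/\Lambda\Pi=\F_{q^2}$. This is absurd, because $c$ acts as a non-trivial field automorphism.

(2) We have $\mathcal Nv_0=v_0+\Lambda\Pi$. Let $\zeta$ generate $\mu_{q^2-1}$. Then
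$$[\zeta,1+a\tau^j]\equiv1+\big(\zeta/\varphi^j(\zeta)-1\big)a\tau^j\pmod{\fJ^{j+1}},$$
and the coefficient of $a\tau^j$ is a unit for $1\le j\le d$. So $\mathcal N$ is generated by commutators and $1+p\fJ$. The reduced trace maps $\fJ$ into $p\cO_v$, and it follows that $\Nrd(\mathcal N)\subseteq1+p^2\cO_v$.

Complete $v_0$ to a basis $v_0,v_1$ of $\Lambda$. For $b\in1+p^2\cO_F$, the map fixing $v_0$ and sending $v_1$ to $v_1b$ lies in $\mathcal N$. The reduced norms of these maps fill $1+p^2\cO_v$. We can therefore correct the reduced norm of any element of $\mathcal N$ without changing the image of $v_0$.
\end{proof}

For $d=1$ and $k_v=\Q_p$, the groups in the next proposition belong to the circle of examples studied in \cite{Pt}.

\begin{prop}\label{local}
(1) If $p=2$, there is a compact open subgroup $U_v$ of $\SL_2(\Delta)$ such that $U_vP_v=\SL_2(\Delta)$ and $\nu(U_v\cap P_v)\supseteq1+2\cO_v$, and in which the order of every torsion element divides $q+1$.

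(2) If $k_v=\Q_3$ and $d$ is odd, there is a compact open subgroup $U_v$ of $\SL_2(\Delta)$ such that $U_vP_v=\SL_2(\Delta)$ and $\nu(U_v\cap P_v)=\Z_3^\times$, and which has no element of order $3$.
\end{prop}

\begin{proof}
(1) Take $U_v=\mu_{q+1}\mathcal N\cap\SL_2(\Delta)$. The assertion about torsion follows from Lemma \ref{N}(1). As $q$ is even, $\mu_{q^2-1}=\mu_{q+1}\times\mu_{q-1}$ with $\mu_{q-1}\subset F$. So every line of $\Delta^2$ contains a vector in $\zeta v_0+\Lambda\Pi$ for some $\zeta\in\mu_{q+1}$. Since $\Nrd(\zeta)=1$, Lemma \ref{N}(2) shows that $U_v$ is transitive on lines. It also shows that $\nu(U_v\cap P_v)$ contains $\Nrd(1+\Pi\cO_\Delta)=1+2\cO_v$.

(2) Take $U_v=\langle\mu_{q^2-1},c\rangle\,\mathcal N\cap\SL_2(\Delta)$. The finite group $\langle\mu_{q^2-1},c\rangle$ has order prime to $3$, so $U_v$ has no element of order $3$. We have $\Nrd(\mu_{q^2-1})=\{\pm1\}$, $\Nrd(c)=(-1)^d=-1$ and $cv_0=v_0$. By Lemma \ref{N}(2), $U_v$ is transitive on the primitive vectors of $\Lambda$. This gives the other two assertions.
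\end{proof}

\section{Existence of one-cusped manifolds in even degree}\label{sec4}

\begin{thm}\label{even}
The symmetric space of each of the groups
$$\SL_{2d}(\R),\quad\SL_{2d}(\C),\quad\SU(d,d)\quad(d\ge1),\qquad\SL_d(\mathbb H)\quad(d\ge4\text{ even})$$
covers an orientable one-cusped manifold. For $d\ge2$, there are infinitely many commensurability classes of such manifolds.
\end{thm}

\begin{proof}
Let $k=\Q(\sqrt{-3})$ for $\SL_{2d}(\C)$, and let $k=\Q$ otherwise. Let $Z=\Q(\sqrt{-23})$ for $\SU(d,d)$, and let $Z=k$ otherwise. Fix an auxiliary prime $\ell$ for $(Z,2d)$.

Choose a central division algebra $D$ of degree $d$ over $Z$ with invariant $1/d$ at one place above $2$, at one place above $\ell$ and, if $k=\Q$, at one place above $3$. In the linear cases, let $D$ be ramified at infinity exactly for $\SL_d(\mathbb H)$, and balance the invariants at one further prime. Put $G=\SL_2(D)$.

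In the unitary case, the primes $2$, $3$ and $\ell$ split in $Z$. Give $D$ the invariant $-1/d$ at the three conjugate places and $0$ elsewhere. Then $D$ has an involution of the second kind, and we let $G$ be the special unitary group of the hyperbolic plane over $D$.

In every case $G$ has $k$-rank one and $G(k_\infty)$ is the required Lie group. Let $P$ be the stabilizer of the first coordinate line, and let $\nu:P\to\mathbb G_m$ be the reduced norm of the first diagonal entry. The semisimple part of $P^1$ is $\SL_1(D)^2$ or $R_{Z/\Q}\SL_1(D)$. Its factors are non-compact at infinity, or trivial, so Section \ref{sec2} applies.

At the place above $2$, choose $U_v$ by Proposition \ref{local}(1). If $k=\Q$ and $d$ is odd, choose $U_3$ by Proposition \ref{local}(2). Then condition (1) of Lemma \ref{cusp} holds. If $k=\Q$, then $\nu(U\cap P(\A_f))=\widehat\Z^\times$ and $T(k)^+\supseteq\Q_{>0}$, so condition (2) holds. If $k=\Q(\sqrt{-3})$, it holds because $k$ has class number one and the cube roots of unity generate $\cO_v^\times/(1+2\cO_v)=\F_4^\times$ for $v\mid2$. Hence $\Gamma=G(k)\cap U$ has one cusp.

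By Lemma \ref{large}, $\Gamma$ has no element of prime order at least $5$. It has no element of order $2$, since $q+1$ is odd at the dyadic place. If $d$ is even or $k\ne\Q$, then $q$ is a power of $4$ and $3\nmid q+1$. In the remaining case, $U_3$ has no element of order $3$. Thus $\Gamma$ is torsion-free. The quotient is orientable because $G(k_\infty)$ is connected.

Commensurable lattices come from groups which are isomorphic up to an automorphism of $k$. For $d\ge2$ the group $G$ is not quasi-split at a place above $\ell$, while any fixed group is quasi-split at almost all places. Varying $\ell$ therefore gives infinitely many commensurability classes.
\end{proof}

\section{Existence of one-cusped manifolds in odd degree}\label{sec5}

We use the following two quadratic extensions $E/k$.
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{c|c|c|c}
\hline
group&$k$&$E$&ramified primes $\fp$, $\fq$\\
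\hline
$\SL_n(\R)$&$\Q$&$\Q(\sqrt{649})$&$11$, $59$\\
$\SL_n(\C)$&$\Q(\sqrt{-19})$&$k(\sqrt{-11})$&the two primes above $11$\\
\hline
\end{tabular}
\end{center}

\begin{lem}\label{field}
In both cases $E$ has class number one. The archimedean place of $k$ and all places above $2$ and $3$ split in $E$. Neither $-1$ nor $-3$ is a square modulo $\fp$.
\end{lem}

\begin{proof}
The residue field at $\fp$ is $\F_{11}$, which gives the last assertion. The splitting holds because $649\equiv1\pmod{24}$, and because $2$ and $3$ are inert in $\Q(\sqrt{-19})$ and unramified in $\Q(\sqrt{-11})$. The biquadratic field has class number one by \cite{BP}.

For $\Q(\sqrt{649})$, the Minkowski bound is less than $13$, and $7$ is inert. The norm of $x+(1+\sqrt{649})/2$ is $x^2+x-162$. Its values at $x=12,0,14$ are $-6$, $-162$ and $48$. For suitable primes $\mathfrak a\mid2$ and $\mathfrak b\mid3$, the ideals $\mathfrak{ab}$, $\mathfrak{ab}^4$ and $\mathfrak a^4\bar{\mathfrak b}$ are therefore principal. So $\mathfrak a$ and $\mathfrak b$ are principal. The values $20$ and $110$ at $x=13,16$ dispose of the primes above $5$ and $11$.
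\end{proof}

\begin{thm}\label{odd}
Let $n=3d$ with $d$ odd. The symmetric spaces of $\SL_n(\R)$ and $\SL_n(\C)$ cover orientable one-cusped manifolds. For $d\ge3$, there are infinitely many commensurability classes of them.
\end{thm}

\begin{proof}
Let $\ell$ be auxiliary for $(E,n)$. Let $D$ be the division algebra over $E$ with invariants $\pm1/d$ at two places above $\ell$ which are conjugate over $k$, and with invariant $0$ elsewhere. It has an involution of the second kind. Let $V$ be the orthogonal sum of a hyperbolic plane and a non-degenerate line over $D$, and put $G=\SU(V)$. Then $G$ has $k$-rank one and $G(k_\infty)=\SL_n(k_\infty)$.

Let $P$ be the stabilizer of an isotropic line. The reduced norm on that line gives $\nu:P\to T=R_{E/k}\mathbb G_m$. The semisimple part of $P^1$ is $R_{E/k}\SL_1(D)\times\SU_1(D)$, which is split at infinity. Hence Section \ref{sec2} applies, and $T(k)^+=E^\times$.

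Write $n=2r+1$. At a finite non-split place $v$, we may scale $V_v$ so that it is the sum of $r$ hyperbolic planes and $\langle1\rangle$. At $\fp$ and $\fq$, let $\pi$ be a uniformizer of $E_v$ with $\bar\pi=-\pi$. Choose a lattice $L_v$ on $V_v$ as follows.
\begin{itemize}
\item If $v$ is inert or $v=\fp$, then $L_v$ is unimodular.
\item If $v=\fq$, then $L_v$ is the sum of $\langle1\rangle$ and a $\pi$-modular lattice of rank $2r$.
\end{itemize}
Each $\SU(L_v)$ is a special maximal compact subgroup \cite[3.11]{Ti}. The quotient $L_\fp/\pi L_\fp$ is a non-degenerate quadratic space over $\F_{11}$. Reduction followed by the spinor norm gives a character
$$\theta:\SU(L_\fp)\longrightarrow\F_{11}^\times/(\F_{11}^\times)^2.$$
Put $U_\fp=\ker\theta$, put $U_v=\SU(L_v)$ at the other non-split places, and let $\Gamma=G(k)\cap U$.

\medskip
\noindent{\bf Step 1}. The group $\Gamma$ has one cusp.

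Choose a Witt basis $e_{\pm1},\dots,e_{\pm r},e_0$ of $L_\fp$ such that $P$ stabilizes the span of $e_1,\dots,e_d$. For a unit $u$ of $E_\fp$, let $g_u$ multiply $e_1,e_0,e_{-1}$ by $u,\bar u/u,1/\bar u$ and fix the other basis vectors. Then $g_u\in P(k_\fp)\cap\SU(L_\fp)$, $\nu(g_u)=u$, and $\theta(g_u)$ is the class of $u$ modulo $\pi$.

Since $\theta(g_{-1})\ne1$, condition (1) of Lemma \ref{cusp} holds at $\fp$. The group $\nu(U\cap P(\A_f))$ contains every unit id\`ele of $E$ which is a square modulo the prime above $\fp$. Since $-1$ is not a square there and $E$ has class number one, condition (2) holds too.

\medskip
\noindent{\bf Step 2}. The group $\Gamma$ is torsion-free.

By Lemma \ref{large}, it suffices to exclude an element $x\in\Gamma$ of order $\rho\in\{2,3\}$. Let $W=(x-1)V$, which is a non-zero non-degenerate subspace. If $\rho=2$, then $1=\Nrd(x)=(-1)^{d\dim W}$. If $\rho=3$, then $W$ is a vector space over the division algebra $D\otimes_EE(\zeta_3)$. In both cases $\dim_DW$ is even, so it equals $2$.

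Let $\delta\in k^\times$ be $(-1)^d$ times the reduced norm of a Gram matrix of $W$. At a non-split place $v$, the space $W_v$ has dimension $2d$, and $\delta\equiv(-1)^d\det W_v$ modulo norms. The scaling of $V_v$ does not matter here, since the dimension is even. Put $\epsilon_v=1$ if $\delta$ is a norm from $E\otimes k_v$, and $\epsilon_v=-1$ otherwise. Hilbert reciprocity says that
\begin{equation}\label{rec}
\prod_v\epsilon_v=1.
\end{equation}
At split places $\epsilon_v=1$. By Lemma \ref{field}, every other place $v$ is finite and prime to $\rho$. So $M_v=L_v\cap W_v$ is an orthogonal summand of $L_v$.

If $v$ is inert, then $M_v$ is unimodular. Its determinant is a unit, and $\epsilon_v=1$.

Let $v=\fq$. A $\pi$-modular lattice has even rank, and the unimodular Jordan component of $L_\fq$ has rank one. Since $M_\fq$ has even rank, it is $\pi$-modular. Its form divided by $\pi$ is alternating modulo $\pi$, and hence has square determinant. Thus $\det M_\fq$ is $(-\pi\bar\pi)^d$ times a square, and $\epsilon_\fq=1$.

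Let $v=\fp$, and let $\beta$ be the determinant of the quadratic space $\overline M=M_\fp/\pi M_\fp$. Then $\epsilon_\fp$ is the Legendre symbol of $-\beta$. If $\rho=2$, then $x$ acts as $-1$ on $\overline M$ and trivially on its complement. So the class of $\beta$ is $\theta(x)=1$. If $\rho=3$, then $s=x-x^{-1}$ is skew-adjoint on $\overline M$ and $s^2=-3$. Composing the bilinear form with $s$ gives an alternating form, so $\beta\det s=3^d\beta$ is a square. Therefore $-\beta$ lies in the square class of $-1$ or of $-3$, and $\epsilon_\fp=-1$.

This contradicts \eqref{rec}, so $\Gamma$ is torsion-free. Orientability and the assertion about commensurability follow as in Theorem \ref{even}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
\underline{Sufficiency} in (1), together with (2), is contained in Theorems \ref{even} and \ref{odd}.

\underline{Necessity}. We may assume $n\ge3$. By the arithmeticity theorem \cite[Chapter IX]{Ma}, a one-cusped lattice comes from a group $G$ of type $A_{n-1}$ and $k$-rank one, where $k$ is $\Q$ or imaginary quadratic. If $G$ is of inner type, then $G=\SL_2(D)$ and $n$ is even. Otherwise $G=\SU(V)$, where $V$ has Witt index one and the archimedean place splits in $E$. By \eqref{iso}, the anisotropic part of $V$ has dimension at most $2$. Hence $n=md$ with $m\in\{2,3,4\}$.
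\end{proof}

\begin{ex}
Let $E=\Q(\sqrt{649})$ and let $\mathfrak Q$ be its prime above $59$. Equip $E^3$ with the hermitian form $x_1\bar y_3+x_2\bar y_2+x_3\bar y_1$, and let $L=\cO_E\oplus\cO_E\oplus\mathfrak Q$. Let $\Gamma\subset\SU(L)$ be the kernel of the spinor norm modulo the prime above $11$. Then $\Gamma\backslash\SL_3(\R)/\mathrm{SO}(3)$ is an orientable one-cusped $5$-manifold.
\end{ex}

This is the case $d=1$ of the construction above.

\section{On transitive subgroups of local unitary groups}\label{sec6}

Throughout this section, $G=\SU(V)$ is defined by a quadratic extension $E/\Q$. We assume that $V$ has Witt index one, that $m\ge3$ and that $d\ge5$. Let $\mathcal P$ be the variety of isotropic lines of $V$. Fix a prime $p$ and a compact subgroup $H$ of $\Aut(G)(\Q_p)$ which is transitive on $\mathcal P(\Q_p)$.

The group $H$ fixes a point of the building. Let $K\subset G(\Q_p)$ be the stabilizer of this point, and let $K^+$ be the pro-unipotent radical of $K$. We describe points of the building by additive norms, as in \cite{BT}.

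We need the following facts about finite groups, which rest on the classification of finite simple groups.

\begin{thm}\label{finite}
(1) (\cite{LPS}, \cite{GGP}) Let $L$ be a finite simple unitary, symplectic or orthogonal group of Witt index $r\ge7$, and let $2\le d\le r-2$. A subgroup of $\Aut(L)$ which is transitive on the totally singular $d$-subspaces contains $L$.

(2) (Hering, Kantor; see \cite{GGP}) Let $M\ge3j$ and $q^j\ge32$. Suppose that a subgroup of $\mathrm{P\Gamma L}_M(q)$ is transitive on $j$-subspaces and does not contain $\PSL_M(q)$. Then $j=1$, and the subgroup normalizes a symplectic group or a proper extension field structure.

(3) (\cite{Gu}) For $d\ge5$, neither $\SL_d(2)$ nor $\SL_d(4)$ has a proper subgroup of $2$-power index.
\end{thm}

\begin{lem}\label{res}
The derived group $S$ of $K/K^+$ is a quasisimple classical group in characteristic $p$. The image of $H$ in $\Aut(L)$ contains $L=S/Z(S)$.
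\end{lem}

\begin{proof}
\noindent{\bf Case 1}. The prime $p$ splits in $E$.

Then $G(\Q_p)=\SL_M(\Delta)$, where $\Delta$ is a division algebra of degree $e$, $d=ej$ and $M=mj$. The set $\mathcal P(\Q_p)$ consists of the flags $A\subset B$ in $\Delta^M$ with $\dim A=\operatorname{codim}B=j$. Let $x_1,\dots,x_M$ be the values of the fixed norm on a splitting basis, the value group of $\Delta$ being $\Z$.

To a flag attach the sum of the values on a splitting basis of $A$, minus the corresponding sum for $\Delta^M/B$, taken modulo $\Z$. This number is unchanged by translating the norm and by duality. So it is $H$-invariant, and hence constant. Coordinate flags and the inequality $M>2j$ show that all $x_i$ are congruent modulo $\Z$. Thus $K=\SL_M(\cO_\Delta)$ and $S=\SL_M(q)$ with $q=p^e$. Moreover $H$ is transitive on the flags of type $(j,M-j)$ over $\F_q$.

Let $H_0$ be the subgroup of $H$ acting by collineations. It has at most two orbits on flags. If it were intransitive on $j$-subspaces, then $H\ne H_0$, and it would be intransitive on $(M-j)$-subspaces too. Two flags with a common member would then lie in the same $H_0$-orbit. This contradicts the connectedness of the incidence graph.

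Hence Theorem \ref{finite}(2) applies, as $q^j=p^d\ge32$. If $j=1$, the number of flags is divisible by a primitive prime divisor of $p^{d(M-1)}-1$. This prime exceeds $d$ and $M$, and it does not divide the order of the normalizers listed in Theorem \ref{finite}(2). So the image of $H$ contains $L$.

\medskip
\noindent{\bf Case 2}. The prime $p$ does not split in $E$.

The Witt index $r$ of $V_p$ is at least $(md-2)/2$, so $r\ge d+2\ge7$. The fixed norm is split by an anisotropic subspace and hyperbolic pairs $e_{\pm i}$, on which it takes values $\pm x_i$. The elements of $H$ are induced by semilinear similitudes, which translate the norm by elements of $\frac12\Z$. Therefore the multiset of values modulo $\Z$ on a splitting basis of a totally isotropic $d$-subspace does not depend on the subspace, up to translation by $\frac12$.

We claim that all $\pm x_i$ are congruent modulo $\Z$. If not, choose the signs so that $x_1,\dots,x_r$ are not all congruent. Taking sums over $d$-subsets shows that they fall into two classes which differ by $\frac12$. Let $u$ and $r-u$ be the sizes of these classes. If a $d$-subset has $t$ members in the first class, then $|2t-d|$ is independent of the subset. Since $2\le d\le r-2$, the number $t$ takes three consecutive values unless $u=1$ or $r-u=1$. In those cases $|2t-d|$ takes the values $d$ and $d-2$. This proves the claim.

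Consequently the relative root system of the reductive quotient contains $D_r$ and is contained in $BC_r$. So $L$ is unitary, symplectic or orthogonal of Witt index $r$. Reduction modulo $K^+$ maps $\mathcal P(\Q_p)$ equivariantly onto the set of its totally singular $d$-subspaces. Now apply Theorem \ref{finite}(1).
\end{proof}

In Case 2, we rescale the $e_{\pm i}$ so that the norm takes the same value on all of them and all the pairs $e_i,e_{-i}$ have the same inner product $\kappa$. Let $y_i$ act as $-1$ on the $i$-th hyperbolic plane and trivially on its complement.

Let $K^\infty$ be the smallest closed normal subgroup of $K$ with prosolvable quotient. It is topologically perfect, it maps onto $S$, and it contains every perfect closed subgroup of $K$.

\begin{lem}\label{lift}
Suppose that $p=2$ does not split in $E$. Let $Y$ be a closed subgroup of $K$ which is normalized by $H$, whose image in $\Aut(G)(\Q_2)$ lies in $H$, and whose image in $K/K^+$ contains $S$. Then $Y\supseteq K^\infty$.
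\end{lem}

\begin{proof}
The group $Y\cap K^\infty$ maps onto $S$. Let $J$ and $J^+$ be the images of $K^\infty$ and $K^\infty\cap K^+$ in $\Aut(G)(\Q_2)$. Then $HJ=HJ^+$. It suffices to show that $J\subseteq H$. Indeed, $Y\cap K^\infty$ is then normal in $K^\infty$, with a quotient which is both pro-$2$ and perfect.

Suppose that $J\not\subseteq H$. Choose a maximal open subgroup $H_1$ of $HJ$ containing $H$, and put $\Omega=HJ/H_1$. The normal pro-$2$ subgroup $J^+$ is transitive on the primitive set $\Omega$. So $\Omega$ is an affine space over $\F_2$, and its translation group $M$ is the image of $J^+$. By Clifford's theorem, $M$ is a sum of conjugate simple $S$-modules. They are non-trivial, since otherwise the perfect group $J$ would act by translations.

Let $\overline V$ be the natural module of $S$, over the residue field $\F\in\{\F_2,\F_4\}$ of $E_2$. It is the only non-trivial composition factor of a $K$-stable lattice in $V_2$. The congruence filtration shows that the simple summands of $M$ occur in $\overline V$ or in $\overline V\otimes\overline V^*$. So each of them is $\overline V$, or else the unique non-trivial composition factor of the module of alternating forms ($\F=\F_2$) or hermitian forms ($\F=\F_4$) on $\overline V$.

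Let $A$ be the span of $e_1,\dots,e_d$, and let $W\subset\overline V$ be its reduction. Let $P'$ be the stabilizer of $A$ in $HJ$. Since $H$ is transitive on $\mathcal P(\Q_2)$, we have $HJ=P'H$. So $P'$ is transitive on $\Omega$.

Let $Q\subset K^\infty$ consist of the elements which stabilize $A$, have determinant $1$ on $W$, and act trivially on $W^\perp/W$. This group is normalized by $P'$. It contains $\SL_d(\cO_{E_2})$, so it maps onto $\SL(W)$, and the kernel $R$ is a pro-$2$ group.

Call a simple $\F_2[\SL(W)]$-module \emph{negative} if it is $W^*$ or the module of alternating, respectively hermitian, forms on $W$. We make two observations.

(a) \emph{No chief factor of $Q$ inside $R$ is negative.} Filter $R$ by the powers of the radical of the $\Z_2$-algebra generated by $Q$. The layers are subquotients of a lattice in the algebra of endomorphisms preserving $A$ and $A^\perp$. Their composition factors therefore occur in $\F$, $W$, $W\otimes W^*$ or $W\otimes W^\sigma$, where $\sigma$ generates $\mathrm{Gal}(\F/\F_2)$. For $d\ge5$, a comparison of highest weights shows that none of them is negative.

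(b) \emph{The $Q$-module $M$ has a negative quotient.} For $\overline V$, take $\overline V/W^\perp$. For the other simple module, restrict forms from $\overline V$ to $W$. The target is simple and non-trivial, so restriction induces a surjection from the unique non-trivial $S$-composition factor.

Let $M'\ne0$ be the largest $Q$-quotient of $M$ which is a sum of negative modules. Its kernel is $P'$-stable, so $P'$ acts transitively on the corresponding quotient $\Omega'$ of $\Omega$. The group $R$ acts on $\Omega'$ by translations, through a $Q$-equivariant homomorphism $R\to M'$. This homomorphism is trivial by (a). Hence $\SL(W)$ acts non-trivially on $\Omega'$, as a normal subgroup of a transitive group. Its orbits all have the same size, which is a power of $2$. This contradicts Theorem \ref{finite}(3).
\end{proof}

We say that an involution in $G(\Q_p)$ has \emph{type $2d$} if its eigenvalue $-1$ has multiplicity $2d$ in the standard representation of degree $md$.

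\begin{prop}\label{inv}
Let $p$ be any prime. Let $Y$ be a closed subgroup of $K$ which is normalized by $H$, whose image in $\Aut(G)(\Q_p)$ lies in $H$, and whose image in $K/K^+$ contains $S$. Then $Y$ contains an involution of type $2d$. If $d$ is even and $p$ does not split, its $(-1)$-eigenspace can be taken to be hyperbolic.
\end{prop}

\begin{proof}
\noindent{\bf Case 1}. The prime $p$ is odd.

It suffices to find such an involution $y$ in $K^\infty$. Indeed, $Y\cap\langle y\rangle K^+$ then contains a conjugate of $y$ by Sylow's theorem. If $p$ splits, take a diagonal matrix in $\SL_M(\Z_p)$ with $2j$ entries $-1$.

If $p$ does not split, we may assume that $\bar\kappa=\pm\kappa$. For $d$ even, take $y_1\cdots y_d\in\SL_r(\Z_p)$. For $\bar\kappa=-\kappa$, take the same element in $\mathrm{Sp}_{2r}(\Z_p)$. For $d$ odd and $\bar\kappa=\kappa$, take the product of $y_1\cdots y_{d-1}$ with the reflections in $e_d+e_{-d}$ and $e_{d+1}+e_{-d-1}$. It lies in the spinor kernel $\Omega_{2r}(\Z_p)$. All these subgroups of $K$ are perfect.

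\medskip
\noindent{\bf Case 2}. The prime $p=2$ does not split.

The root subgroups of $K$ for the roots $\pm\varepsilon_i\pm\varepsilon_j$ and $\pm2\varepsilon_i$ generate a perfect group, by the commutator relations. So they lie in $K^\infty$. The special unitary group of the $i$-th hyperbolic plane is $\SL_2(\Q_2)$, and $K$ contains an Iwahori subgroup of it. The identity
$$\left(\begin{pmatrix}1&1\\0&1\end{pmatrix}\begin{pmatrix}1&0\\-2&1\end{pmatrix}\right)^2=-1$$
shows that $y_i\in K^\infty$. By Lemma \ref{lift}, $Y$ contains $y_1\cdots y_d$.

\medskip
\noindent{\bf Case 3}. The prime $p=2$ splits.

Let $F/\Q_2$ be unramified of degree $d$, and embed $\cO_F$ in $M_j(\cO_\Delta)$. This gives $\SL_m(\cO_F)\subset K$. Let $\zeta\in F$ have order $2^d-1$, and put $s=\mathrm{diag}(\zeta,\zeta,\zeta^{-2},1,\dots,1)$. After conjugation by $K^+$, we may assume that $s\in Y$.

Since $s$ has odd order, its centralizer in $Y$ maps onto its centralizer in the image of $Y$ in $K/K^+$. The latter contains the upper left block $\SL_2(2^d)$. Let $Y_1$ be a minimal closed subgroup of the former which maps onto this block. Then $Y_1$ is topologically perfect.

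The element $\zeta$ is not Galois conjugate to $\zeta^{-2}$ or to $1$. So the centralizer of $s$ in $\mathrm{GL}_M(\Delta)$ is the product of $\mathrm{GL}_2(F)$ and a group acting on the remaining coordinates. The projection of $Y_1$ to the second factor is pro-$2$, hence trivial. Thus $Y_1\subseteq\SL_2(\cO_F)$.

Choose $t\in Y_1$ of order $2^d-1$. By the Frattini argument, some $w\in Y_1$ conjugates $t$ to $t^{-1}$. This $w$ interchanges the two eigenlines of $t$ in $F^2$ and has determinant $1$. Hence $w^2=-1$ on $F^2$, and $w^2$ is an involution of type $2d$.
\end{proof}

\section{Non-existence of one-cusped manifolds for $\SU(a,b)$}\label{sec7}

We use the solution of the congruence subgroup problem in the following form. The centrality of the congruence kernel is due to Raghunathan \cite{Ra}, and its computation to Prasad and Raghunathan \cite{PrR}.

\begin{thm}\label{csp}
Let $G=\SU(V)$ be isotropic over $\Q$, with $G(\R)=\SU(a,b)$ and $a\ge b\ge2$. Then every arithmetic subgroup of $G(\Q)$ is a congruence subgroup.
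\end{thm}

\begin{proof}[Proof of Theorem \ref{main2}]
The case $a=b$ is part of Theorem \ref{even}. Let $a>b\ge9$, and let $\Gamma$ be a one-cusped lattice of isometries of $X$. We show that $\Gamma$ contains an involution.

By \cite[Chapter IX]{Ma}, $\Gamma$ is an arithmetic subgroup of $\Aut(G)(\Q)$. Here $G=\SU(V)$, the field $E$ is imaginary quadratic, and $V=V_1\perp V_0$ with $V_1$ a hyperbolic plane and $V_0$ anisotropic. Since $a\ne b$, we have $m\ge3$. If $m\le4$, then $b\le2d$. If $m\ge5$, then \eqref{iso} applied to $V_0$ gives $b-d<d$. In both cases $d\ge5$.

The group $\Gamma$ is transitive on $\mathcal P(\Q)$, which is dense in each $\mathcal P(\Q_p)$. So the closure $H_p$ of $\Gamma$ in $\Aut(G)(\Q_p)$ is transitive on $\mathcal P(\Q_p)$, and Section \ref{sec6} applies. Write $K_p$, $S_p$ and $L_p$ for the groups attached to $H_p$ there.

Let $\Gamma_0\subset G(\Q)$ be the inverse image of $\Gamma$, and let $U$ be its closure in $G(\A_f)$. By strong approximation and Theorem \ref{csp}, $U$ is open and $\Gamma_0=G(\Q)\cap U$. Put $Y_p=U\cap G(\Q_p)$.

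We claim that the image of $Y_p$ in $K_p/K_p^+$ contains $S_p$. The second derived group of $\Gamma$ lies in the image of $\Gamma_0$. So, by Lemma \ref{res}, the image of $U$ in $\Aut(L_p)$ contains $L_p$. The image of the normal subgroup $Y_p$ is therefore trivial or contains $L_p$. If it is trivial, then $L_p$ is a composition factor of the projection of $U$ to $K_\ell$ for some $\ell\ne p$. The only non-abelian composition factor of that projection is $L_\ell$. But the groups in Lemma \ref{res} are too large to admit isomorphisms across characteristics. This proves the claim.

By Proposition \ref{inv}, each $Y_p$ contains an involution $t_p$ of type $2d$. For almost all $p$ we take for $t_p$ the involution which is $-1$ on $V_1$ and $1$ on $V_0$. We now find a non-degenerate plane $W\subset V$ such that, at every non-split prime $p$, the space $W_p$ is isometric to the $(-1)$-eigenspace of $t_p$.

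If $d$ is even, take $W=V_1$. Suppose that $d$ is odd. Fix a non-degenerate line in $V_0$, and let $W$ be its sum with a line of $V_1$ on which the form is $\langle\lambda\rangle$, where $\lambda\in\Q^\times$. The discriminant of $W$ is a fixed constant times $\lambda^d$. Since no condition is imposed at the non-split real place, $\lambda$ can be chosen to give the required class modulo local norms at every finite prime. Hermitian spaces over $p$-adic fields are classified by dimension and discriminant, so $W$ has the required property.

Let $t\in G(\Q)$ be $-1$ on $W$ and $1$ on $W^\perp$. By Witt's theorem, $t$ is conjugate to $t_p$ in the full unitary group over $\Q_p$, and this is clear at split primes as well. The centralizer of $t$ contains elements of every determinant, so the two are conjugate in $G(\Q_p)$. Moreover $t\in Y_p$ for almost all $p$. Thus $gtg^{-1}\in U$ for some $g\in G(\A_f)$.

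By strong approximation, $g=u\gamma$ with $u\in U$ and $\gamma\in G(\Q)$. Then $\gamma t\gamma^{-1}\in G(\Q)\cap U=\Gamma_0$. This involution is not central, because $m\ge3$. Hence its image in $\Gamma$ has order $2$.
\end{proof}

The last example shows that the obstruction really is torsion.

\begin{ex}
Let $d$ be odd, let $b\ge9$ satisfy $d<b<3d/2$, and put $a=3d-b$. Then the symmetric space of $\SU(a,b)$ covers a one-cusped orbifold but no one-cusped manifold.
\end{ex}

\begin{proof}
Let $E=\Q(\sqrt{-7})$, and let $D$ be a division algebra of degree $d$ over $E$ with an involution of the second kind. Let $V$ be the sum of a hyperbolic plane and a line of signature $(a-d,b-d)$ over $D$. Define $P$ and $\nu$ as in Theorem \ref{odd}. The line is indefinite, so Section \ref{sec2} applies with $T(\Q)^+=E^\times$. Take every $U_p$ to be special. Since $E$ has class number one, Lemma \ref{cusp} gives a one-cusped orbifold. As $a>b\ge9$, Theorem \ref{main2} excludes a manifold.
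\end{proof}

\end{document}
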